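\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\setenumerate{label=\textup{(}\roman*\textup{)}}
\newcommand{\AAA}{\mathbb{A}}\newcommand{\CC}{\mathbb{C}}\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}\newcommand{\QQ}{\mathbb{Q}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\EM}{\mathsf{K}}\newcommand{\Ch}{\mathsf{C}}
\newcommand{\tY}{\widetilde{Y}}\newcommand{\hZ}{\widehat{Z}}
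\DeclareMathOperator{\HK}{HK}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Cyl}{Cyl}

\title[Representation by nilmanifolds]{The structure theory of directional Gowers norms: Representation by nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given subgroups $H_1,\dots,H_k$ of a finite abelian group $G$, the \emph{directional Gowers norm} of a function on $G$ is an average over boxes having one side in each $H_i$. Austin posed the problem of describing the functions for which this norm is large.

We prove an inverse theorem that holds for every $k$, every $G$ and every choice of subgroups, with bounds independent of the group and the subgroups. The obstructions are approximate cocycles with values in simplicial nilmanifolds. If $|G|$ has no small prime factor, they become maps to a single nilmanifold, defined on an intersection of $H_i$-invariant sets, which take every box arbitrarily close to a Host--Kra box.

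The two main tools are a representation of invariant functions on powers of an abelian group by simplicial nilmanifolds, and a rigidity theorem for measurable maps between these spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite abelian group, let $k\ge2$ and let $H_1,\dots,H_k\le G$. A \emph{box} is a configuration $(x+\omega\cdot h)_{\omega\in\{0,1\}^k}$ with $h_i\in H_i$. The directional Gowers norm of $f\colon G\to\CC$ is given by
\[
 \|f\|^{2^k}=\EE_{x\in G}\,\EE_{h_i\in H_i}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}f(x+\omega\cdot h),
\]
where $\mathcal C$ is complex conjugation. These norms, like the box seminorms of Host \cite{H09}, control the configurations in the multidimensional Szemer\'edi theorem.

When every $H_i$ equals $G$ we have the usual Gowers norm, whose obstructions are polynomial maps to nilmanifolds. This is due to Green, Tao and Ziegler \cite{GTZ} for the integers, and to Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGS} for all finite abelian groups. The second result rests on the nilspace theory of Antol\'\i n Camarena and Szegedy \cite{CS12}. In that theory a connectivity hypothesis forces a nilspace of finite rank to be a nilmanifold, a theorem reproved and extended by Gutman, Manners and Varj\'u \cite{GMV2}.

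For general subgroups there are no cubes of higher dimension, and so there is no nilspace to which this theorem could be applied. Austin \cite{A1,A2} posed the inverse problem in this setting. He studied its extremal case, the \emph{partial difference equation}
\begin{equation}\label{eq:pde}
 \sum_\omega(-1)^{|\omega|}\phi(x+\omega\cdot h)=0,\qquad \phi\colon G\to\TT=\RR/\ZZ.
\end{equation}
The solutions include polynomials and arbitrary $H_i$-invariant functions, and also group cocycles of every degree. The inverse problem itself has been solved for special arrangements. Mili\'cevi\'c \cite{M21} treated one family of norms over finite fields. The case of three directions in a plane was settled very recently: see Ziegler \cite{Z26}, who also describes an earlier proof by Astra over finite fields and obtains a weak structure theorem for general box factors.

This paper has two aims.
\begin{itemize}
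\item We prove an inverse theorem for all arrangements of subgroups in all finite abelian groups (Theorem \ref{thm:general}).
\item We develop a substitute for the representation of nilspaces as nilmanifolds that applies in this setting (Proposition \ref{prop:represent} and Theorem \ref{thm:rigid}).
\end{itemize}

The result is simplest to state under a connectivity hypothesis, which here is the absence of small primes. The obstructions then come from the analogue of \eqref{eq:pde} with values in a nilmanifold. A \emph{box nilmanifold} is a nilmanifold $X$ with an algebraic family of boxes, in which the last vertex is determined by the others (Definition \ref{def:box}). A \emph{cell} is a set $B=B_1\cap\dots\cap B_k\subseteq G$ where $B_i$ is $H_i$-invariant. A map $\phi\colon B\to X$ is an \emph{$\varepsilon$-solution} if it sends every box contained in $B$ to within $\varepsilon$ of a box of $X$.

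\begin{theorem}\label{thm:simple}
Fix $k\ge2$ and $\delta>0$. Assign a number $\varepsilon(X,F)>0$, in any way, to each box nilmanifold $X$ and continuous $1$-bounded $F\colon X\to\CC$. Then there are $c,p_0>0$ and a finite list of pairs $(X,F)$ with the following property.

Let $G$ be a finite abelian group whose order has no prime factor below $p_0$, let $H_1,\dots,H_k$ be any subgroups, and let $f$ be $1$-bounded with $\|f\|\ge\delta$. Then there are a pair $(X,F)$ in the list, a cell $B$ with $|B|\ge c|G|$, and an $\varepsilon(X,F)$-solution $\phi\colon B\to X$ such that
\[
 \big|\EE_{x\in B}f(x)\overline{F(\phi(x))}\big|\ge\tfrac12\delta^{2^k}.
\]
\end{theorem}

The converse also holds (Proposition \ref{prop:converse}). The theorem covers, for instance, all arrangements of subspaces of $\mathbb F_p^n$, uniformly in $n$ and in $p\ge p_0$. Theorem \ref{thm:general} has no restriction on the primes, and has a more elaborate target.

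The bounds are ineffective, and we do not know whether one may take $\varepsilon=0$ or $B=G$. For the special arrangements mentioned above, the earlier results are more precise than ours.

Several ideas are taken from earlier work.
\begin{itemize}
\item Lifting to $H_1\times\dots\times H_k$ is the finite form of Host's magic extension \cite{H09}. The relevance of group cohomology was found by Austin \cite{A1}.
\item We use ultraproducts as Elek and Szegedy \cite{ES} do for hypergraphs, and as Szegedy \cite{S12} does for Gowers norms. Our free extensions are relative Aldous--Hoover representations.
\item Section \ref{sec:weak} is a measure-theoretic relative of the polygroupoids of Goodrick, Kim and Kolesnikov \cite{GKK}, and ends with the same commutator argument.
\item The triviality of small cocycles is used much as in \cite{CS12,GMV2} and in the work of Austin and Moore \cite{AM}.
\item Nilpotent groups enter through the lower central series of a simplicial loop group, following Kan, Curtis, and Bousfield and Kan \cite{BK}. A different link between nilspaces and simplicial homotopy theory appears in \cite{BR}.
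\end{itemize}

\subsection{Structure of the paper}
Section \ref{sec:defs} defines the targets and states the general theorem. Section \ref{sec:main} deduces both inverse theorems from a representation statement (Proposition \ref{prop:represent}) and a rigidity statement (Theorem \ref{thm:rigid}). The first is proved in Section \ref{sec:enough}, assuming the second. The second is proved in Section \ref{sec:cocycle}. The appendix contains a closure lemma and the converse to Theorem \ref{thm:simple}.

\section{Definitions and statements}\label{sec:defs}

\subsection{Box nilmanifolds}
A nilmanifold is a quotient $N/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice. Every compact space below carries a fixed metric.

\begin{definition}\label{def:box}
A \emph{box nilmanifold} is a nilmanifold $X=N/\Gamma$ together with connected rational subgroups $N_S$, for $S\subseteq[k]$, which decrease as $S$ increases and satisfy
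\[
 N_\emptyset=N,\qquad [N_S,N_T]\subseteq N_{S\cup T},\qquad N_{[k]}=\{1\}.
\]
For $g\in N_S$, let $[g]_S\in N^{\{0,1\}^k}$ equal $g$ at those $\omega$ with $\omega_i=1$ for all $i\in S$, and equal $1$ elsewhere. These elements generate a group $\HK(N_\bullet)$. The \emph{boxes} of $X$ are the points of its image in $X^{\{0,1\}^k}$.
\end{definition}

A filtration of degree $k-1$ gives an example, with $N_S=N_{|S|}$. Taking $X=\TT$ and $N_S=\RR$ for $S\ne[k]$ gives \eqref{eq:pde}.

Order the sets $S$ by size. By the commutator condition, each element of $\HK(N_\bullet)$ is an ordered product $\prod_{S\neq[k]}[g_S]_S$. If its entries at all $\omega\ne\vec1$ lie in $\Gamma$, then so does each $g_S$, by induction, and hence so does the last entry. Thus the last vertex of a box is a function of the others. The set of boxes is compact, so this function is continuous.

\subsection{Some notation}
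Unless we say otherwise, $G=H_1+\dots+H_k$. Write $\cP$ for the family of proper subsets of $[k]$, and put
\[
 V=\prod_{i\in[k]}H_i,\qquad V_A=\prod_{i\in A}H_i,\qquad K=\ker(V\to G).
\]
The group $K$ acts on $V_A$ by translation, with kernel $L_A$. Functions on $G$ are the same as $K$-invariant functions on $V$. Cells are the intersections of $K$-invariant subsets of the $V_A$, $A\in\cP$.

Throughout, $v\in V$ and $\kappa_0,\kappa_1,\ldots\in K$ are independent and uniform. We also use independent uniform \emph{labels} $\xi_{A,J}\in\{0,1\}^{\NN}$, for $A\in\cP$ and finite non-empty $J\subset\NN$.

We use basic simplicial homotopy theory as in \cite{GJ}. In particular, simplicial groups are Kan complexes, and surjections between them are Kan fibrations. The coboundary is written $\partial$. The simplicial groups $\Ch(\Lambda,e)$ and $\EM(\Lambda,e)$ have as $n$-simplices the normalized $\Lambda$-valued $e$-cochains, respectively $e$-cocycles, on $\Delta^n$. The first is contractible, and the second is an Eilenberg--Mac~Lane space. We write $Z^I$ for the path space of $Z$, and $Z(T)$ for the set of maps from an ordered simplicial complex $T$ to $Z$. The cone on $T$ with apex $w$ is $T*w$.

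\subsection{Simplicial nilmanifolds}

\begin{definition}
A \emph{simplicial nilmanifold} is a quotient $Z=N/\Gamma$ of simplicial groups in which the $N_n/\Gamma_n$ are nilmanifolds of bounded step, with continuous structure maps. A \emph{simplicial pro-nilmanifold} $Z=N/\Gamma$ is the inverse limit of a sequence of these, along homomorphisms that are surjective on both $N$ and $\Gamma$.

A simplicial map $Z\to Z'$ is \emph{affine} if it is equivariant for a homomorphism $N\to N'$ of inverse systems. We call $Z$ \emph{ergodic} if $\pi_0(Z)$ is a point, or equivalently if $\pi_0(N)=1$.
\end{definition}

Homotopy groups and components always refer to the underlying simplicial set, with the topology ignored. Any vertex may serve as base point, after conjugating $\Gamma$. A compact orbit of a closed, degreewise connected simplicial subgroup of $N$ is again a simplicial pro-nilmanifold, because the stabilizer has discrete and cocompact image at each finite level. Each $Z_n$ carries Haar measure.

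Let $T$ be a finite contractible complex. Then $Z(T)=N(T)/\Gamma(T)$, and restriction from $T*w$ to $T$ is onto for both $N$ and $\Gamma$. So the extensions of a given $z\in Z(T)$ to $T*w$ form a compact homogeneous space of $\ker(N(T*w)\to N(T))$. A Haar random point of this space is a \emph{Haar cone} on $z$.

\begin{lemma}\label{lem:cones}
A Haar cone on $z$ restricts to a Haar cone on $z|_s$, for every simplex $s$ of $T$. A Haar cone on a Haar random simplex is a Haar random simplex. If $Z$ is ergodic, the apex of any Haar cone is Haar distributed.
\end{lemma}
\begin{proof}
The complex $T\cup(s*w)$ is contractible, so every map from it to $N$ extends to $T*w$. Restriction from $T*w$ to $s*w$ is therefore equivariant under a surjection of the groups that act on the two spaces of cones. This gives the first claim. The second is the disintegration of Haar measure. The third holds because, when $\pi_0(N)=1$, every vertex of $N$ is the end of an edge starting at $1$.
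\end{proof}

\subsection{Nil-diagrams and their cocycles}
A \emph{pro-nil-diagram} $Z$ consists of simplicial pro-nilmanifolds $Z_A=N_A/\Gamma_A$, for $A\in\cP$, and commuting affine maps $Z_A\to Z_{A'}$ for $A'\subseteq A$. If each $Z_A$ is a simplicial nilmanifold, we speak of a \emph{nil-diagram}. Put
\[
 Z_{\cP}=\varprojlim_{A\in\cP}Z_A,\qquad Z_A^-=\varprojlim_{A'\subsetneq A}Z_{A'},
\]
and similarly for $N$ and $\Gamma$. A \emph{class function} is a continuous $1$-bounded function $F$ on $\prod_AZ_{A,0}$ that takes the same value at the two ends of every edge of $Z_\cP$.

\begin{definition}\label{def:cocycle}
An \emph{$\varepsilon$-cocycle} $\psi$ on a cell $B$ consists of $K$-invariant functions
\[
 \psi_{A,n}\big(v_A;\ \kappa_0,\dots,\kappa_n;\ (\xi_{A',J})_{A'\subseteq A,\,J\subseteq\{0,\dots,n\}}\big)\in Z_{A,n}\qquad(A\in\cP,\ n\le1/\varepsilon).
\]
We require that for \emph{every} $v$ above $B$, and each $A$ and $n$, the following holds with probability at least $1-\varepsilon$ in $\kappa$ and $\xi$. The faces of $\psi_{A,n}$ are within $\varepsilon$ of the corresponding values of $\psi_{A,n-1}$, and its image in each $Z_{A',n}$ is within $\varepsilon$ of $\psi_{A',n}$.

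For a class function $F$ and $x\in B$, we put $F^\psi(x)=\EE_{\kappa,\xi}F((\psi_{A,0})_A)$, using any $v$ above $x$.
\end{definition}

When $\varepsilon$ is small, the quantity averaged here is nearly independent of $\kappa$ and $\xi$.

\begin{example}
Let $k=2$. Take $Z_\emptyset=\EM(\TT,1)$ and $Z_{\{i\}}=\Ch(\TT,0)$, with the maps $\partial$. Then $\pi_0(Z_\cP)=\TT$. Given a character $\chi$ of $K$, choose extensions $\chi_i$ of it along the injections $K\to H_i$. The functions $\chi(\kappa_1-\kappa_0)$ and $\chi(\kappa_0)-\chi_i(v_i)$ define an exact cocycle. Its class is the character $\chi_2(v_2)-\chi_1(v_1)$ of $G$.
\end{example}

\subsection{Structural results}
The general inverse theorem is the following.

\begin{theorem}\label{thm:general}
Fix $k\ge2$ and $\delta>0$, and assign a number $\varepsilon(Z,F)>0$ to each nil-diagram $Z$ and class function $F$. Then there are $c>0$ and a finite list of pairs $(Z,F)$ with the following property.

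Let $G=H_1+\dots+H_k$ be any finite abelian group, and let $f$ be $1$-bounded with $\|f\|\ge\delta$. Then there are a pair $(Z,F)$ in the list, a cell $B$ with $|B|\ge c|G|$, and an $\varepsilon(Z,F)$-cocycle $\psi$ on $B$ such that
\[
 \operatorname{Re}\EE_{x\in B}f(x)\overline{F^\psi(x)}\ge\tfrac34\delta^{2^k}.
\]
\end{theorem}

If the $H_i$ do not generate $G$, one applies this on each coset of their sum. The converse is immediate. One fixes $\kappa$ and $\xi$, approximates $F$ by a sum of products of functions on the $Z_{A,0}$, and applies the Gowers--Cauchy--Schwarz inequality on $V$. For Theorem \ref{thm:simple} the converse reads as follows.

\begin{proposition}\label{prop:converse}
For each $(X,F)$ and $\eta>0$ there is $\varepsilon>0$ such that the following holds. If $\phi$ is an $\varepsilon$-solution on a cell $B$ of density at least $c$, and $f$ is $1$-bounded with $|\EE_Bf\,\overline{F\circ\phi}|\ge\eta$, then $\|f\|\ge\delta(X,F,\eta,c)>0$.
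\end{proposition}

\section{The main steps in the structural result}\label{sec:main}

We pass to a limit object and condition on the $H_i$-invariant functions. For each $A$ this leaves a random array, which we identify with a simplicial pro-nilmanifold. We then make the maps between these arrays affine. Finally we show that the dual function of $f$ depends only on the resulting point of $\pi_0(Z_\cP)$.

\subsection{Arrays}
An \emph{array} is a family $Y=(Y_J)$ of standard Borel random variables, indexed by the finite non-empty sets $J\subset\NN$. We require that $Y_J$ determine $Y_{J'}$ for $J'\subseteq J$, and that the law be invariant under increasing maps $\NN\to\NN$. Thus $Y_J$ is a random simplex of dimension $|J|-1$.

A simplicial pro-nilmanifold with its Haar measures is an array. So is the family $\Omega$ of independent uniform labels, one for each $J$, which we may identify with $\prod_e\Ch(\TT,e)$. A \emph{measurable map} from an array is a sequence of Borel maps on simplices that commutes almost surely with the face maps. A \emph{Borel map} between simplicial spaces commutes with the face maps everywhere. Degeneracies are ignored in both cases.

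An extension $Y'\to Y$, meaning a measure-preserving measurable map, is \emph{free} if for each $J$
\begin{equation}\label{eq:free}
 Y'_J\ \text{ is independent of }\ \big(Y,(Y'_{J'})_{J'\not\supseteq J}\big)\ \text{ given }\ \big(Y_J,(Y'_{J'})_{J'\subsetneq J}\big).
\end{equation}
In other words, $Y'$ is sampled from $Y$ one simplex at a time, with fresh randomness for each simplex. Freeness is preserved by composition and by relatively independent pullback. By martingale convergence in \eqref{eq:free}, it is also preserved by increasing limits. If $Y'\to Y$ is free, then
\begin{equation}\label{eq:stable}
 Y'\times\Omega\cong Y\times\Omega\quad\text{over }Y.
\end{equation}
To see this, note that $Y'_J$ together with the label of $J$ has a non-atomic law given the last variable in \eqref{eq:free}. Rokhlin's theorem parametrizes this law by a uniform variable. By \eqref{eq:free}, these variables are independent of each other and of $Y$.

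\subsection{Limit objects}
Now let $G$ and the $H_i$ be ultraproducts of finite abelian groups, with Loeb measure. An \emph{index} is a pair $\sigma=(A,J)$, with $A\in\cP$ and $J\subset\NN$ finite and possibly empty. Let $\cF_\sigma$ be generated by the internal $K$-invariant subsets of $V_A\times K^J$ and the null sets. For a family $\cD$ of indices, $\cF_\cD$ denotes the join.

A \emph{closed system} consists of countable algebras $\cA_\sigma$ of internal $K$-invariant sets, compatible with inclusions of indices and with permutations of $\NN$. Writing $Y_\sigma$ for the list of their indicator functions, we require that
\begin{equation}\label{eq:closed}
 \EE(1_E\mid\cF_\cD)\ \text{ is a function of }\ Y_\cD=(Y_\tau)_{\tau\in\cD}
\end{equation}
whenever $E\in\cA_\sigma$ and $\cD$ is a family of sub-indices of $\sigma$. Put $y=(Y_{A,\emptyset})_{A\in\cP}$. Let $\tY_\sigma$ consist of $Y_\sigma$ and the labels $\xi_\tau$, $\tau\subseteq\sigma$. Once we condition on $y$, we have arrays $Y_A=(Y_{A,J})_J$ and $\tY_A=(\tY_{A,J})_J$.

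Similarly, let $L\le K$ be internal. A \emph{closed array} for $L$ is given by countable algebras of internal $L$-invariant subsets of $K^J$, $J\ne\emptyset$. These must be compatible as above and must satisfy \eqref{eq:closed} for the $L$-invariant $\sigma$-algebras $\cF_J$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:closure}
Any countable family of internal $K$-invariant sets lies in a closed system such that, for almost every $v$ and every $A$:
\begin{enumerate}
\item the law of $Y_A$ given $y$ is its law given $v_A$;
\item with $v_A$ fixed, $Y_A$ is a closed array for $L_A$;
\item if no standard prime divides $|K|$, then every measurable $\ZZ/q$-valued cocycle of positive degree on $\tY_A$ is almost surely a coboundary.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:markov}
Condition on $y$ and fix $u\in\NN$. Let $\cD_1,\cD_2$ be finite families of indices containing $u$, each closed under passing to sub-indices containing $u$. Suppose that $|J|\ge2$ for all $(A,J)\in\cD_1\setminus\cD_2$. Then $\tY_{\cD_1}$ and $\tY_{\cD_2}$ are independent given $\tY_{\cD_1\cap\cD_2}$.
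\end{lemma}
\begin{proof}
Translate all variables by $-\kappa_u$. For $u\in\sigma$, this turns $\cF_\sigma$ into the full Loeb algebra of the other variables of $\sigma$. By Fubini's theorem for Loeb measure \cite{ES}, $\cF_\sigma$ is independent of the join of the $\cF_\tau$ with $u\in\tau\not\supseteq\sigma$, given those with $u\in\tau\subsetneq\sigma$. By \eqref{eq:closed} the same holds for the $Y_\tau$, and hence for the $\tY_\tau$.

If $|J|\ge2$, then $y$ is a function of the $Y_\tau$ with $u\in\tau\not\supseteq\sigma$, so the statement survives conditioning on $y$. Now add the members of $\cD_1\setminus\cD_2$ one at a time, in order of size.
\end{proof}

\subsection{Representation and rigidity}
The following two statements are the core of the paper.

\begin{proposition}\label{prop:represent}
Every closed array has a free extension that is an ergodic simplicial pro-nilmanifold.
\end{proposition}

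A \emph{refinement} is an affine map $Z''\to Z$ for which $N''\to N$ and $\Gamma''\to\Gamma$ are surjective with contractible kernels.

\begin{theorem}\label{thm:rigid}
Let $\psi\colon Z\to Z'$ be a measurable map of simplicial pro-nilmanifolds, with $Z$ ergodic. Then there are a refinement $r\colon Z''\to Z$, an affine map $\alpha\colon Z''\to Z'$, and a Borel homotopy $\eta\colon Z''\to(Z')^I$ from $\alpha$ to a map equal to $\psi\circ r$ almost everywhere. Moreover, every refinement is a free extension.
\end{theorem}

We assume both for the rest of this section.

\subsection{Constructing the diagram}
Call a pro-nil-diagram \emph{fibrant} if the maps $Z_A\to Z_A^-$, $N_A\to N_A^-$ and $\Gamma_A\to\Gamma_A^-$ are Kan fibrations. Here the lattices are the stabilizers of a vertex of $Z_A$ and of its images.

\begin{lemma}\label{lem:orbit}
Let $Z$ be a fibrant diagram over a downward closed family $\cD\subseteq\cP$. Each component of the limit $Z_\cD$ is an orbit of the identity component of $N_\cD$, and is a simplicial pro-nilmanifold.
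\end{lemma}
\begin{proof}
Let $z=(z_A)$ be a simplex, and take its first vertex as base point. We lift the $z_A$ to compatible simplices $n_A$ of $N_A$ with trivial first vertex, in order of increasing $|A|$. Any such lift of $z_A$ is compatible with the earlier ones up to a simplex of $\Gamma_A^-$ with trivial first vertex. That simplex lifts to one of $\Gamma_A$ with trivial first vertex, which we use to correct $n_A$.

This proves the first claim. It follows that any two vertices of a component are joined by an edge, so components are compact.
\end{proof}

Fix a closed system as in Lemma \ref{lem:closure}, and condition on a typical value of $y$.

\begin{proposition}\label{prop:diagram}
There are a fibrant pro-nil-diagram $Z$ and measurable maps $\psi_A\colon\tY_A\to Z_A$, commuting with the projections, such that the following holds. Each $\tY_A$ is isomorphic as an array to an ergodic simplicial pro-nilmanifold $Z_A^0$. Under this isomorphism, $\psi_A$ is a section of an affine deformation retraction $r_A\colon Z_A\to Z_A^0$ which is a trivial Kan fibration.
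\end{proposition}
\begin{proof}
Suppose this has been done for all $A'\subsetneq A$. Let $Y'$ consist of $Y_A$ and the labels $\xi_{A',J}$ with $A'\subsetneq A$. The earlier maps give $\psi^-\colon Y'\to Z_A^-$. The two ends of a random edge of $Y'$ are independent, so $\psi^-$ lands almost surely in one component $Z'$ of $Z_A^-$. By Lemma \ref{lem:orbit}, $Z'$ is a simplicial pro-nilmanifold.

By Proposition \ref{prop:represent} and Theorem \ref{thm:rigid}, $Y'$ has a free extension $Z''$ on which $\psi^-$ is joined by a homotopy $\eta$ to an affine map $\alpha$. Put $Z_A^0=Z''\times\Omega$. By \eqref{eq:stable}, this is isomorphic over $Y'$ to $Y'\times\Omega=\tY_A$. Define
\[
 Z_A=\{(x,\gamma)\in Z_A^0\times(Z')^I\colon\gamma(0)=\alpha(x)\},\qquad \psi_A(x)=(x,\eta(x)),
\]
and map $Z_A$ to $Z'\subseteq Z_A^-$ by $\gamma(1)$. This is the mapping path space of $\alpha$. Likewise $N_A$ and $\Gamma_A$ are mapping path groups, over unions of components of $N_A^-$ and $\Gamma_A^-$. All the claims now follow from the standard properties of mapping path spaces.
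\end{proof}

\subsection{The class determines the dual function}
Let $f$ be internal and $1$-bounded on $G$. Let $g$ be its dual function, so that $|g|\le1$ and $\EE f\bar g=\|f\|^{2^k}$. On $V$, the function $g$ is an average of products of functions that each omit a variable. It is therefore measurable with respect to the join of the Loeb algebras of the $V_A$, $A\in\cP$.

Since $g(v)=g(v-\kappa_0)$, it is also measurable with respect to $\bigvee_A\cF_{A,\{0\}}$. We choose the closed system so that $g$ is a function of
\[
 p=(\tY_{A,\{0\}})_{A\in\cP}.
\]
Almost surely, $g$ is the same function of $(\tY_{A,\{1\}})_A$. Write $P=\pi_0(Z_\cP)$. By Lemma \ref{lem:orbit}, this is a compact metrizable space.

\begin{proposition}\label{prop:class}
Given $y$, the value of $g$ is almost surely a function of the class of $\psi(p)$ in $P$.
\end{proposition}
\begin{proof}
Let $p,p'$ be two copies of $p$ that are independent over this class. It suffices to show that $g(p)=g(p')$. We will construct a random vertex $w$ such that $(p,w)$ and $(p',w)$ are each distributed as the ends of the edge $(\tY_{A,\{0,1\}})_A$.

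Define complexes, in order of decreasing $|A|$, by
\[
 S_A=\{p,p'\}\cup\bigcup_{A\subsetneq A'\in\cP}T_{A'},\qquad T_A=S_A*u_A.
\]
Let $o$ be one more vertex. We order the vertices as $p,p',o$, then the $u_A$ in order of construction, and then $w$.

\emph{Step 1.} We construct random maps $a_A\colon T_A\to\tY_A=Z_A^0$ and $b_A\colon T_A*o\to Z_A$, compatible with the projections. We require that $a_A$ take the given values at $p$ and $p'$, that $b_A=\psi_Aa_A$ on $T_A$, and that each simplex $a_A(s)$ be Haar distributed.

The vertices $\psi(p)$ and $\psi(p')$ are joined by an edge of $Z_\cP$. This edge and a degenerate one define all the $b_A$ on $\{p,p'\}*o$. So at stage $A$, the map $a_A$ is already prescribed on $S_A$, and $b_A$ on $S_A*o$.

Let $c$ be a Haar cone, with apex $u_A$, on $r_Ab_A\colon S_A*o\to Z_A^0$. Put $a_A=c|_{T_A}$. Its simplices are Haar distributed by Lemma \ref{lem:cones}. The maps $\psi_Aa_A$ and $b_A$ together lift $c$ on $T_A\cup(S_A*o)$. Since $r_A$ is a trivial fibration, this lift extends to $T_A*o$. All choices can be made Borel, because the spaces involved are compact and metrizable.

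\emph{Step 2.} We extend $a_A$ to $T_A*w$, now in order of increasing $|A|$. Write $t_A(s)$ for the value on $s*w$. We arrange the following for every non-empty simplex $s$ of $T_A$.
\begin{quote}
$(*)$ Given all the maps $a$ and the earlier maps $t_{A'}$, the law of $t_A(s)$ is that of $\tY_{A,s*w}$ conditioned on $\tY_{A,s}=a_A(s)$ and on $\tY_{A',s*w}=t_{A'}(s)$ for $A'\subsetneq A$.
\end{quote}
Suppose $(*)$ holds for all $A'\subsetneq A$. By Lemma \ref{lem:markov}, applied at a vertex of $s$, the conditioning data in $(*)$ then have the same joint law as in $\tY$. So the conditional law is almost surely defined.

Sample $t_A(s)$ for the simplices $s\ni u_A$ in order of size. Each time, use the conditional law of $\tY_{A,s*w}$ given all its proper sub-indices that contain $u_A$. By Lemma \ref{lem:markov} at $u_A$, property $(*)$ holds for these $s$. If $u_A\notin s$, then $t_A(s)$ is a face of $t_A(s*u_A)$, and $(*)$ follows from Lemma \ref{lem:markov} at a vertex of $s$.

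Now take $s=\{p\}$. By $(*)$ and Lemma \ref{lem:markov}, the tuple $(t_A(p))_A$ has the law of $(\tY_{A,\{0,1\}})_A$. The same holds for $p'$. The two edges share their end $w$, and so $g(p)=g(w)=g(p')$ almost surely.
\end{proof}

\subsection{The space of classes}
In general $P$ is an inverse limit of finite unions of nilmanifolds. We need this in the following form.

\begin{lemma}\label{lem:finite}
Every continuous $1$-bounded function on $P$ is a uniform limit of class functions of nil-diagrams that are quotients of $Z$.
\end{lemma}
\begin{proof}
Choosing finite levels in order of increasing $|A|$, we write $Z$ as an inverse limit of nil-diagrams $Z'$. Each $Z'_{\cP,n}$ is compact, and the orbits of $N'_{\cP,n}$ in it are open. Let $M$ be the group of vertices of the identity component of $N'_\cP$. It is normal and rational, so $M\backslash Z'_{\cP,0}$ is a finite union of nilmanifolds.

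By Lemma \ref{lem:orbit}, $P$ maps to these spaces. Points of one $M$-orbit are joined by an edge, so by compactness these maps separate the points of $P$. It therefore suffices to treat a continuous function $F$ on $M\backslash Z'_{\cP,0}$.

Let $O$ be the union of the $N'_{\cP,1}$-orbits of degenerate edges. Then $F$ agrees at the two ends of any edge in $O$. By Lemma \ref{lem:orbit}, all edges of $Z_\cP$ map into $O$. As $O$ is open, the same is true for some finite level $Z''$ above $Z'$. Pull $F$ back to $Z''$ and extend it by Tietze's theorem.
\end{proof}

Let $Z_\square$ be the limit of the diagram $(A,\omega)\mapsto Z_A$, where $A\in\cP$ and $\omega\in\{0,1\}^A$. A vertex of $Z_\square$ gives one vertex of $Z_\cP$ for each $\omega\in\{0,1\}^k$. The next proposition is the only place where the hypothesis on primes is used.

\begin{proposition}\label{prop:connected}
Suppose that no standard prime divides $|K|$. Then $P$ is an inverse limit of box nilmanifolds $X$, and each projection $\pi\colon P\to X$ sends the vertices of $Z_\square$ to boxes.
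\end{proposition}
\begin{proof}
Fix a base vertex of $Z_\cP$. The lattices make the $N_A$ into a diagram of pro-unipotent groups over $\QQ$. Put $\hZ_A=N_A(\AAA)/N_A(\QQ)$, where $\AAA$ is the ring of adeles. This is the inverse limit of the finite covers of the finite levels of $Z_A$. It is a principal bundle over $Z_A$, whose group $\widehat\Gamma_A$ is a simplicial profinite group built from finite nilpotent ones.

We claim that $\hZ_A\to Z_A$ is a weak equivalence. Using central series and the Dold--Kan correspondence, we write it as a countable tower of principal $\EM(\ZZ/q,e)$-bundles. The obstruction to lifting a Borel section through one step is a Borel class in $H^{e+1}(Z_A;\ZZ/q)$. These groups vanish by Lemma \ref{lem:closure}(iii) and Corollary \ref{cor:small}(i), as $Z_A$ deformation retracts to $Z_A^0$. So there is a section.

Hence $\pi_0(\widehat\Gamma_A)$ is trivial, and for $e\ge1$ the group $\pi_e(\widehat\Gamma_A)$ is a direct summand of
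\[
 \pi_e(\hZ_A)=\pi_eN_A(\AAA)/\pi_eN_A(\QQ),
\]
which is divisible. A divisible profinite group is trivial, and the claim follows.

The functor $N\mapsto N(\AAA)/N(\QQ)$ commutes with our limits. Indeed, at a finite level a point of the limit is given by adelic points $n_A$ satisfying equations $n_A\mapsto n_{A'}\gamma_{AA'}$, with the $\gamma_{AA'}$ rational. These equations define a torsor under a unipotent $\QQ$-group. So they have a rational solution $(x_A)$, and the points $n_Ax_A^{-1}$ are compatible. In particular, the maps $\hZ_A\to\hZ_A^-$ are Kan fibrations.

A weak equivalence between two such fibrant diagrams induces a weak equivalence of limits. We conclude that
\[
 P=\mathbf N(\AAA)/\mathbf N(\QQ),\quad\text{where }\mathbf N=\pi_0(N_\cP),
\]
and that every component of $Z_\square$ meets the image of $N_\square(\AAA)$. Thus $P$ is the inverse limit of the nilmanifolds $X=N/\Gamma$, where $N$ is a finite-dimensional rational quotient of $\mathbf N$ and $\Gamma$ is a lattice in $N(\QQ)$. By strong approximation, the vertices of $Z_\square$ map into the orbit of the real group $N_{\square,0}$ in $X^{\{0,1\}^k}$.

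Let $N_S\le N$ be the image of
\[
 M_S=\{(n_A)\in N_{\cP,0}\colon n_A=1\text{ unless }A\supseteq S\}.
\]
These groups satisfy Definition \ref{def:box}. It remains to show that $N_{\square,0}$ is generated by the elements $[n]_S$ with $n\in M_S$. Order the sets $S$ by size, and suppose that an element of $N_{\square,0}$ is trivial at the vertices $1_{S'}$ for all $S'$ before $S$. Its value $n$ at $1_S$ has the same $A$-coordinate as its value at $1_{S\cap A}$, so $n\in M_S$. Divide by $[n]_S$ and continue.
\end{proof}

\begin{lemma}\label{lem:solution}
Let $\pi$ be as in Proposition \ref{prop:connected}, let $F_X$ be a continuous $1$-bounded function on $X$, and let $F$ be a class function extending $F_X\circ\pi$. For each $\varepsilon>0$ there is $\varepsilon'>0$ such that every $\varepsilon'$-cocycle $\psi$, on a cell $B$ of any finite $G$, gives an $\varepsilon$-solution $\phi\colon B\to X$ with $|F^\psi-F_X\circ\phi|\le\varepsilon$.
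\end{lemma}
\begin{proof}
Extend $\pi$ to $\prod_AZ_{A,0}$ by passing to a nearest vertex of $Z_\cP$. By compactness, a nearly compatible tuple is close to a compatible one. So, for $v$ above $B$, two independent samples of $\pi((\psi_{A,0})_A)$ are close with probability $1-O_k(\varepsilon')$. Their law therefore concentrates near a point, which we call $\phi(x)$. It may be chosen to depend only on the image $x$ of $v$, because the law does.

A box in $B$ lifts to a product set $\prod_i\{v_i,v_i'\}\subseteq V$. Choose one value of $(\kappa,\xi)$ for which, at all $2^k$ vertices, the tuple $(\psi_{A,0})_A$ is nearly compatible and projects close to $\phi$. The value of $\psi_{A,0}$ at the vertex $\omega$ depends only on $\omega|_A$. So these values lie close to a vertex of $Z_\square$, and $\phi$ is close to a box.
\end{proof}

\subsection{Completing the proofs of Theorems \ref{thm:general} and \ref{thm:simple}}

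\begin{proof}[Proof of Theorem \ref{thm:general}]
Suppose that for every finite list and every $m$ there is a counterexample with $c=1/m$. Take an ultraproduct along which the lists become exhaustive and $m\to\infty$. Put $\delta_0=\delta^{2^k}$ and $\eta=\delta_0/30$, and construct $g$ and the closed system as above.

Fix a typical $y$. By Proposition \ref{prop:class} and Lemma \ref{lem:finite}, there are a pair $(Z,F)$ and compatible measurable maps $\psi_A\colon\tY_A\to Z_A$ with
\[
 \EE\big(|g-F(\psi(p))|\bigm|y\big)<\eta.
\]
Put $\varepsilon=\varepsilon(Z,F)$. In degrees at most $1/\varepsilon$, approximate the $\psi_A$ in measure by maps $\psi_A'$ that depend on finitely many sets of the closed system and finitely many bits of the labels. Let $B$ be the set where $\psi'$ satisfies Definition \ref{def:cocycle}. The conditions for $A$ involve only $v_A$, so $B$ is an internal cell. If the approximation is good enough, then $B$ contains almost all of the fibre of $y$, by Lemma \ref{lem:closure}(i). Finally, round $F(\psi'(p))$ by at most $\eta$, to a $1$-bounded function $u$ with values in $\QQ[i]$. We may assume that $\EE(|g-u|\mid y)<3\eta$.

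As $y$ varies, only countably many pairs $(B,u)$ occur. Also $\operatorname{Re}\EE(f\bar g\mid y)>\delta_0-\eta$ with positive probability. So for one of these pairs, the event
\[
 E=B\cap\{\operatorname{Re}\EE(f\bar u\mid y)>\delta_0-4\eta\}
\]
has positive measure. Fix one triple $(Z,F,\psi')$ that produced this pair.

The event $E$ is determined by $y$, so it can be approximated by finite disjoint unions of internal cells. Hence it has density greater than $1-\eta$ in some internal cell $B'\subseteq B$ of positive measure. Then $\psi'$ is an $\varepsilon$-cocycle on $B'$, and
\[
 \operatorname{Re}\EE_{B'}f\,\overline{F^{\psi'}}\ge\delta_0-7\eta>\tfrac34\delta_0.
\]
By \L o\'s's theorem, this contradicts the choice of the counterexamples.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
First let $G=\sum_iH_i$. We repeat the last proof with $p_0=m$, so that no standard prime divides $|K|$. We use Proposition \ref{prop:connected} in place of Lemma \ref{lem:finite}, and keep the pro-nil-diagram as the target. For the accuracy of the cocycle we take the number $\varepsilon'$ that Lemma \ref{lem:solution} gives for $\min(\varepsilon(X,F),\eta/4)$. We obtain an $\varepsilon(X,F)$-solution whose correlation with $f$ has real part at least $\frac34\delta_0$.

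In general, the $2^k$-th power of the norm of $f$ is at least $\frac34\delta_0$ on at least a proportion $\delta_0/4$ of the cosets of $\sum_iH_i$. Apply the previous case to each such coset, and keep those that give the most popular pair $(X,F)$. The union of their cells is a cell, and the correlation on it is at least $\frac9{16}\delta_0$.
\end{proof}

\section{Enough nilmanifolds}\label{sec:enough}

We now prove Proposition \ref{prop:represent}. Let $Y$ be a closed array for $L\le K$. Lemma \ref{lem:markov} holds for $Y$ with the same proof, using the coordinates $\kappa_u\bmod L$ and $\kappa_j-\kappa_u$. Let $Y^e$ be the array that records $Y$ only on the faces of dimension at most $e$. There are two parts to the argument.
\begin{enumerate}[label=(\arabic*)]
\item Up to a free extension, $Y^e\to Y^{e-1}$ is a principal bundle for a compact abelian group.
\item If $Y^{e-1}$ is represented by a pro-nilmanifold, then Theorem \ref{thm:rigid} makes this bundle algebraic.
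\end{enumerate}

\subsection{The structure groups}\label{sec:weak}

\begin{proposition}\label{prop:weak}
Let $e\ge1$. There are a compact metrizable abelian group $C$ and a measurable $C$-valued $e$-cochain $\Phi$ on $Y$ such that:
\begin{enumerate}
\item $\rho=\partial\Phi$ is a cochain on $Y^{e-1}$;
\item given $Y^{e-1}$, on each simplex $\Phi$ is Haar distributed among the solutions of $\partial\Phi=\rho$;
\item $Y^e$ is a free extension of $R=(Y^{e-1},\Phi)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\sigma=\{0,\dots,e\}$. Write $\beta_\sigma=(Y_\tau)_{\tau\subsetneq\sigma}$ and $\cF_\sigma^-=\bigvee_{\tau\subsetneq\sigma}\cF_\tau$. For $u\notin\sigma$, consider the horn
\[
 \Lambda^u=(Y_{(\sigma\setminus i)\cup u})_{i\in\sigma}.
\]
Let $R_\sigma$ be the conditional law of $\Lambda^u$ given $Y_\sigma$. It is a function of $Y_\sigma$, and it determines $\beta_\sigma$.

\emph{Step 1: removing the free part.} Let $w$ be a further vertex, and consider the law of $\Lambda^w$ given $Y_{\sigma\cup u}$. By Lemma \ref{lem:markov} at $0$, it equals $R_\sigma$. By the same lemma at $u$, it depends only on $\Lambda^u$. So $R_\sigma$ is a function of $\Lambda^u$.

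By the definition of $R_\sigma$, the variable $Y_\sigma$ is independent of $\Lambda^u$ given $R_\sigma$. Given $\Lambda^u$, it is independent of all the $Y_{\tau\cup u}$ with $\tau\not\supseteq\sigma$. Hence, given $R_\sigma$, it is independent of the data on all other faces of dimension at most $e$. That is, $Y^e$ is a free extension of the array generated by the $R_\sigma$. It follows that, on an $(e+1)$-simplex, the value of $R$ on any facet is a function of its values on the other facets.

\emph{Step 2: transport.} Let $\sigma'=\{0',\dots,e'\}$ be a disjoint copy of $\sigma$, with variables $\kappa'$. Let $\Sigma$ consist of the $Y_\tau$ with $\tau\subseteq\sigma\cup\sigma'$ and $|\tau|\le e+1$, where $\tau$ omits both $i$ and $i'$ for some $i$. Replacing $i$ by $i'$ one vertex at a time, we see that $R_{\sigma'}$ is a function of $(R_\sigma,\Sigma)$. Likewise $R_\sigma$ is a function of $(R_{\sigma'},\Sigma)$.

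If we fix the differences $\kappa_i'-\kappa_i$, then $\Sigma$ becomes $\cF_\sigma^-$-measurable. By \eqref{eq:closed}, $R_\sigma$ is therefore independent of $\Sigma$ given $\beta_\sigma$, and the same holds for $\sigma'$. So $\Sigma$ determines an isomorphism between the law of $R_\sigma$ given $\beta_\sigma$ and the law of $R_{\sigma'}$ given $\beta_{\sigma'}$. As $\beta_\sigma$ and $\beta_{\sigma'}$ are independent, almost all of these laws are isomorphic to a single probability space $E$.

By Rokhlin's theorem we may write $R_\sigma=(\beta_\sigma,r(\kappa))$, where $r(\kappa)\in E$ is independent of $\cF^-_\sigma$. Then
\[
 r(\kappa')=U(\kappa,\kappa')\,r(\kappa),
\]
where $U$ is a function of $\Sigma$ with values in the Polish group $\Aut(E)$.

We will use the following uniqueness principle. Suppose that two $\Aut(E)$-valued variables are $\cF_\sigma^-$-measurable once the differences are fixed, and that they agree on $r(\kappa)$. Then they are equal almost surely, since the pair is independent of $r(\kappa)$. This gives
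\[
 U(\kappa',\kappa'')\,U(\kappa,\kappa')=U(\kappa,\kappa''),\qquad U(\kappa,\kappa'+\lambda)=U(\kappa,\kappa')
\]
for almost all $\kappa,\kappa',\kappa''$ and $\lambda\in L$. For a typical $\kappa^0$, put $h(\kappa)=U(\kappa^0,\kappa)$. Then $h$ is $\cF_\sigma$-measurable, and $U(\kappa,\kappa')=h(\kappa')h(\kappa)^{-1}$.

By \eqref{eq:closed} with $\cD=\{\sigma,\sigma'\}$, it follows that $U$ is a function of $(Y_\sigma,Y_{\sigma'})$. By Step 1, this pair is independent of $\Sigma$ given $(R_\sigma,R_{\sigma'})$. So $U$ is a function of $(R_\sigma,R_{\sigma'})$, and $h$ is a function of $R_\sigma$. Conversely $r$ is a function of $h$, as we see by fixing $\kappa$ in the identity $r(\kappa')=h(\kappa')h(\kappa)^{-1}r(\kappa)$.

\emph{Step 3: the group.} Let $m_\beta$ be the law of $h$ given $\beta_\sigma=\beta$. Let $C$ be the group of those $c\in\Aut(E)$ for which $m_\beta c=m_\beta$ for almost all $\beta$. It is closed and preserves a probability measure on $\Aut(E)$. So it lies in $Q^{-1}Q$ for any compact set $Q$ of measure greater than $1/2$, and it is compact.

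Given $R_\sigma=(\beta,r)$ and $\beta_{\sigma'}=\beta'$, the law of $U$ is $m_{\beta'}h(\beta,r)^{-1}$. This does not depend on $r$, because $r$ is independent of $\Sigma$. Hence $m_\beta$ is carried by a single coset $h_\beta C$. Write $h=h_\beta\Phi_\sigma$. Then $\Phi_\sigma$ is Haar distributed in $C$ and independent of $\beta_\sigma$, and $(\beta_\sigma,\Phi_\sigma)$ generates the same $\sigma$-algebra as $R_\sigma$. With Step 1, this proves (iii).

\emph{Step 4: the relation.} Let $\sigma_0,\dots,\sigma_{e+1}$ be the facets of an $(e+1)$-simplex, and write $\Phi_i=\Phi_{\sigma_i}$. The facets $\sigma_i$ and $\sigma_{i+1}$ differ in one position. As in Step 2, there is a transport $W$ from $\sigma_{i+1}$ to $\sigma_i$ which is determined by $Y^{e-1}$ and the other $\Phi_j$. For an independent simplex $\kappa''$, the uniqueness principle gives $U(\sigma_i,\kappa'')W=U(\sigma_{i+1},\kappa'')$. Thus $W=h(\sigma_i)h(\sigma_{i+1})^{-1}$.

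Now condition on $Y^{e-1}$. We have just seen that $\Phi_i\Phi_{i+1}^{-1}$ is a function of the other $\Phi_j$. By Lemma \ref{lem:markov}, the values of $\Phi$ on faces that share a vertex are independent and Haar distributed. This applies to any $e+1$ of the $\Phi_j$. So their joint law is invariant under multiplying $\Phi_i$ and $\Phi_{i+1}$ on the right by the same element of $C$.

The commutator of these operations for $i=0$ and $i=1$ multiplies only $\Phi_1$ by a commutator. But $\Phi_1$ is determined by the other $\Phi_j$, so $C$ is abelian. The operations then generate the kernel of $\sum_i(-1)^i\Phi_i$. Using again that $\Phi_1$ is determined by the rest, the law is carried by one coset of this kernel. This proves (i). The values of $\Phi$ on the faces through one vertex parametrize the solutions of $\partial\Phi=\rho$, which gives (ii).
\end{proof}

\subsection{The inductive step}

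\begin{proof}[Proof of Proposition \ref{prop:represent}]
We construct free extensions $Z^{(e)}\to Y^e$ by simplicial pro-nilmanifolds, together with compatible affine maps $Z^{(e)}\to Z^{(e-1)}$ that are surjective on groups and lattices. Their inverse limit is then a free extension of $Y$. Any such extension is ergodic, because the two ends of a Haar random edge are independent. The vertices of $Y^0$ are independent, so we may take $Z^{(0)}=\Omega$.

Let $e\ge1$, and take $C$, $\Phi$, $\rho$ and $R$ from Proposition \ref{prop:weak}. A free resolution of the dual of $C$ presents $C$ as the kernel of a surjection $m\colon\Theta\to\Theta'$, where $\Theta$ and $\Theta'$ are countable products of circles. Put
\[
 \mathsf E=\Ch(\Theta,e)\times\Ch(\Theta',e-1),\qquad D(\Phi,\Psi)=(\partial\Phi,\ m\Phi+\partial\Psi).
\]
The image of $D$ is
\[
 \mathsf T=\{(\lambda,\lambda')\colon\partial\lambda=0,\ \partial\lambda'=m\lambda\}.
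\]
In each degree, both $\mathsf T$ and $\ker D$ are products of circles, as one sees by contracting $\Delta^n$ to a vertex. In particular $\mathsf T$ is a simplicial pro-nilmanifold.

Apply Theorem \ref{thm:rigid} to $(\rho,0)\colon Z^{(e-1)}\to\mathsf T$. We get a refinement $Z''$ and an affine map $\alpha\colon Z''\to\mathsf T$ homotopic to $(\rho,0)$. Lifting the homotopy through $D$ gives a Borel map $b\colon Z''\to\mathsf E$ with $(\rho,0)=\alpha+Db$ almost everywhere. The fibre product
\[
 Z'=\{(z,x)\in Z''\times\mathsf E\colon Dx=\alpha(z)\}
\]
is a simplicial pro-nilmanifold.

Write $x+b(z)=(\Phi_1,\Psi)$, and let $s$ be a Borel section of $m$. Then $\Phi=\Phi_1+\partial(s\Psi)$ takes values in $C$ and satisfies $\partial\Phi=\rho$. This identifies $Z'$, as an array, with
\[
 (Z''\times_{Y^{e-1}}R)\times\Ch(\Theta',e-1).
\]
So $Z'\to R$ is free. By Proposition \ref{prop:weak}(iii), the array $Y^e\times_RZ'$ is free over both $Y^e$ and $Z'$. By \eqref{eq:stable}, we may take $Z^{(e)}=Z'\times\Omega$.
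\end{proof}

\section{Cocycle theory}\label{sec:cocycle}

It remains to prove Theorem \ref{thm:rigid}. We first treat maps to $\EM(\TT,n)$, that is, $\TT$-valued cocycles, and then pass to general targets. Here $H^*(Z;\Lambda)$ denotes the cohomology of everywhere defined Borel cochains. We quote two results.

\begin{theorem}[Wigner \cite{W73}; see also \cite{AM}]\label{thm:wigner}
The Borel group cohomology $H^q(\RR^d,\ZZ)$ vanishes for $q>0$.
\end{theorem}

\begin{theorem}[{\cite[Chapters III and IV]{BK}; see also \cite{D73}}]\label{thm:bk}
Let $\mathsf F$ be the Kan loop group of a reduced, nilpotent simplicial set with finitely many simplices in each degree. Let $\mathsf F^{(s)}$ be its quotient by the $s$-th term of the lower central series. Then the towers $\{\pi_j\mathsf F^{(s)}\}_s$ and $\{H_j(B\mathsf F^{(s)})\}_s$ are pro-isomorphic to $\pi_j\mathsf F$ and $H_j(B\mathsf F)$ respectively, by the natural maps.
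\end{theorem}

\subsection{Small cocycles}
In this subsection, $S$ is either an ergodic simplicial pro-nilmanifold or a connected simplicial abelian group that is finite in each degree. Lemma \ref{lem:cones} holds in both cases. Implied constants depend only on $n$.

\begin{lemma}\label{lem:subdivide}
Let $n\ge1$, let $c$ be a Borel $n$-cocycle on $S$, and let $E\subseteq S_n$ be a Borel set whose measure $\eta$ is small in terms of $n$. Then $c=\partial b+c'$ for Borel cochains $b$ and $c'$ with the following properties. Every value of $c'$ is a signed sum of $O(1)$ values of $c$ outside $E$. The same holds for $b$, outside a set of measure $O(\eta)$.
\end{lemma}
\begin{proof}
For a simplex $t$ of dimension at most $n$, take successive Haar cones until dimension $n$ is reached. Let $\mu(t)$ be the probability that the result lies in $E$. Put $\mu(\emptyset)=\eta$.

Let $\Cyl(\Delta^j)$ be the complex that joins $\Delta^j$ to its barycentric subdivision. Its simplices are the sets $\tau_0\cup\{w_{\tau_1},\dots,w_{\tau_l}\}$, where $\tau_0\subseteq\tau_1\subsetneq\dots\subsetneq\tau_l$ are faces and $\tau_0$ may be empty. It is a cone on the contractible complex $T$ formed by $\Delta^j$ and the cylinders on its proper faces.

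By induction on $j\le n$, we extend each $s\in S_j$ to a map $\hat s\colon\Cyl(\Delta^j)\to S$, compatibly with faces. The map is already defined on $T$. For a Haar cone on it, Lemma \ref{lem:cones} gives $\EE\mu(t*w)=\mu(t)$ for every simplex $t$ of $T$ of dimension less than $n$, including the empty one. By Markov's inequality, with positive probability $\mu(t*w)=O(\mu(t))$ for all these $t$. We choose such a cone as a Borel function of $s$ \cite[Corollary 18.7]{K95}.

An $n$-simplex of $\hat s$ can now lie in $E$ only if $\mu(s|_{\tau_0})\gg1$. This never happens when $\tau_0=\emptyset$. Otherwise it happens only for a set of $s$ of measure $O(\eta)$. Let $c'(s)$ be the value of $c$ on the subdivision of $s$. Let $b(s)$ be its value on the chain in $\hat s$ that gives the usual chain homotopy between the identity and subdivision.
\end{proof}

\begin{corollary}\label{cor:small}
Let $n\ge1$.
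\begin{enumerate}
\item An $n$-cocycle supported on a set of small measure $\eta\ge0$ is the coboundary of a cochain supported on a set of measure $O(\eta)$.
\item $H^n(S;\RR)=0$, and so $H^n(S;\TT)\cong H^{n+1}(S;\ZZ)$.
\item A $\TT$-valued $n$-cocycle that is small in measure is the coboundary of a cochain that is small in measure.
\item If $S$ is a pro-nilmanifold, every class in $H^n(S;\TT)$ comes from a finite level.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), let $E$ be the support, so that $c'=0$. For (ii), let $E$ be the set where $c$ is large, so that $c'$ is bounded. By Lemma \ref{lem:cones}, $c'$ is the coboundary of $s\mapsto\pm\EE c'(s*w)$, the average being over Haar cones. In (iii) we can make $c'$ uniformly small. It then lifts to a real cocycle, and the same average applies.

For (iv), approximate the cocycle $\rho$ in measure by a cochain $\rho_0$ on a finite level. Apply (iii) on that level to $\partial\rho_0$. This changes $\rho_0$ slightly into a cocycle $\rho_1$. Now apply (iii) to $\rho-\rho_1$.
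\end{proof}

\subsection{Cocycles with values in the circle}

\begin{lemma}\label{lem:compare}
For an ergodic simplicial nilmanifold $Z=N/\Gamma$, there is a natural isomorphism $H^*(Z;\ZZ)\cong H^*(B\Gamma;\ZZ)$.
\end{lemma}
\begin{proof}
We first show that $N$ has the Borel cohomology of a point. The logarithm identifies $N$ with a simplicial real vector space with $\pi_0=0$. By the Dold--Kan correspondence, this is linearly homotopy equivalent to the diagonal of the bar construction $(p,q)\mapsto U_p^q$ of a simplicial vector space $U$, finite-dimensional in each degree. By the Eilenberg--Zilber theorem, we may compute with the double complex of Borel functions on $U_p^q$. By Theorem \ref{thm:wigner}, its cohomology in the $q$ direction is $\ZZ$ in degree $0$. This proves the assertion.

Now consider Borel functions on $N_p\times\Gamma_p^q$, the nerve of the action of $\Gamma$ on $N$. The action is free and has a Borel fundamental domain, so this double complex computes $H^*(Z;\ZZ)$. On the other hand, fix $q$. The complex in $p$ is the diagonal of the double complex of Borel functions on $N_a\times\Gamma_b^q$. As $\Gamma_b^q$ is countable and $N$ is acyclic, this has the cohomology of $\Gamma_\bullet^q$. So the total cohomology is also that of $(p,q)\mapsto\Gamma_p^q$, which is $H^*(B\Gamma;\ZZ)$.
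\end{proof}

\begin{proposition}\label{prop:linear}
Let $Z$ be an ergodic simplicial pro-nilmanifold, and let $\rho$ be a Borel $\TT$-valued $n$-cocycle on it, with $n\ge1$. Then, on some refinement $Z''$, we have $\rho=\lambda+\partial b$ with $b$ Borel and $\lambda\colon Z''\to\EM(\TT,n)$ affine.
\end{proposition}
\begin{proof}
Refinements can be pulled back. So by Corollary \ref{cor:small}(iv) we may assume that $Z=N/\Gamma$ is a simplicial nilmanifold. As the step is bounded, $B\Gamma$ is a nilpotent space. Its fundamental group is finite and its homotopy groups are finitely generated. Attaching finitely many cells in each degree, we find a surjective weak equivalence $\mathsf F\to\Gamma$ with $\mathsf F$ as in Theorem \ref{thm:bk}.

For large $s$ this map factors through $\mathsf F^{(s)}$, which is a free nilpotent group of finite rank in each degree. Let $Z^{(s)}$ be the simplicial nilmanifold with lattice $\mathsf F^{(s)}$, and put $Z''=\varprojlim Z^{(s)}$. The kernels of the maps $\mathsf F^{(s)}\to\Gamma$ have pro-trivial homotopy groups. So do their real Malcev completions, since completion is exact. The inverse limits of both towers are therefore contractible, and $Z''\to Z$ is a refinement.

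By Corollary \ref{cor:small}(ii) and Lemma \ref{lem:compare}, $\rho$ corresponds to a class $\mu\in H^{n+1}(B\Gamma;\ZZ)$. By the defining adjunction of the loop group, there is a simplicial homomorphism $\chi\colon\mathsf F\to\EM(\ZZ,n)$ such that $\mu=\chi^*\iota$ on $B\mathsf F$, where $\iota$ is the fundamental class. It factors through the abelianization. By Theorem \ref{thm:bk}, the identity $\mu=\chi^*\iota$ already holds on $B\mathsf F^{(s)}$ for large $s$.

By naturality, on $Z^{(s)}$ the class of $\rho$ is pulled back from $\EM(\TT,n)$, along the affine map induced by $\chi$. Finally, a Borel $n$-cocycle on $\EM(\TT,n)$ is a function $c\colon\TT\to\TT$ such that $\sum_i(-1)^ic(x_i)=0$ whenever $\sum_i(-1)^ix_i=0$. After subtracting the coboundary $c(0)$, it is a Borel homomorphism, and hence multiplication by an integer.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
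We begin with the last statement. Let $Z''\to Z$ be a refinement, and let $M$ be the kernel of $N''\to N$. Both kernels are contractible. So the lifts of a simplex of $Z$ with a given boundary form one orbit of the simplices of $M$ with trivial boundary. If such an element of $M$ is placed on a face $J$ of a larger simplex, it extends to an element that is trivial on all faces $J'\not\supseteq J$. Invariance of Haar measure under these elements gives \eqref{eq:free}.

Next we write $Z'$ as a countable, well-ordered tower $(Z_j')$ of principal $\EM(\TT,e)$-bundles. The lower central series gives a tower of bundles whose groups are simplicial tori. The dual of a simplicial torus corresponds to a cochain complex of free abelian groups. Both its subcomplex of cocycles and the quotient by that subcomplex are free, with zero differential. So each torus is an extension of two products of groups $\EM(\TT,e)$.

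After a Borel trivialization on $e$-simplices, a lift through one step of the tower is a solution of an equation $\partial\Phi=\rho$, with $\rho$ a Borel cocycle. If this equation holds almost everywhere, then Corollary \ref{cor:small}(i) corrects $\Phi$ on a null set so that it holds everywhere. We may therefore assume that $\psi$ is a Borel map. Write $\psi_j$ for its projection to $Z_j'$.

We construct compatible refinements $Z_j\to Z$, affine maps $\alpha_j\colon Z_j\to Z_j'$ and Borel homotopies $\eta_j$ from $\alpha_j$ to $\psi_j$. At limit stages we take inverse limits. For a successor stage, lift $\eta_j$ to a Borel homotopy in $Z_{j+1}'$ that ends at $\psi_{j+1}$. This is possible one dimension at a time, because continuous surjections of compact metrizable spaces have Borel sections. The start of the lifted homotopy is a Borel section $\zeta$ of the principal $\EM(\TT,e)$-bundle
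\[
 q\colon E=\alpha_j^*Z_{j+1}'\to Z_j.
\]
So $\theta(x)=x-\zeta(q(x))$ is a Borel $e$-cocycle on the simplicial pro-nilmanifold $E$.

Suppose first that $e=0$. Then $\theta$ is constant on components, so the image of $\zeta$ is a component of $E$. It is an orbit of the identity component of the group of $E$, and this identity component maps isomorphically onto the group of $Z_j$. So $\zeta$ is already affine, and we take $Z_{j+1}=Z_j$.

Now suppose that $e\ge1$, so that $E$ is ergodic. By Proposition \ref{prop:linear}, we have $\theta=\lambda+\partial b$ on a refinement $E''$ of $E$. Put
\[
 Z_{j+1}=\{(x,\Phi)\in E''\times\Ch(\TT,e-1)\colon\partial\Phi=\lambda(x)\}.
\]
We check that this refines $Z_j$. The maps on groups and lattices are surjective. The kernels for $E''\to Z_j$ are weakly equivalent to $\EM(\RR,e)$ and $\EM(\ZZ,e)$, and $\lambda$ acts on their $e$-th homotopy groups as multiplication by an integer. On the fibre of $E''\to Z_j$, whose $e$-th homotopy group is $\TT$, the cocycles $\lambda$ and $\theta$ have the same periods. So this integer is $1$. The kernels for $Z_{j+1}\to Z_j$ are thus homotopy fibres of weak equivalences, and are contractible.

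Let $\alpha_{j+1}$ be the affine map $Z_{j+1}\to E\to Z_{j+1}'$. It differs from $\zeta$ by $\theta=\partial(\Phi+b)$. A linear contraction of $\Ch(\TT,e-1)$ gives a homotopy from $\theta$ to $0$. Adding it to the lifted homotopy gives $\eta_{j+1}$, which still lies over $\eta_j$. This completes the induction.
\end{proof}

\appendix
\section{Two technicalities}

\begin{proof}[Proof of Lemma \ref{lem:closure}]
Each conditional expectation in \eqref{eq:closed} is measurable with respect to countably many internal invariant sets. We add these sets, symmetrize, and repeat countably many times.

In each round we also add the level sets of the following functions. Let $c$ be a $\ZZ/q$-valued cochain on $\tY_A$ that depends on finitely many of the present sets and on finitely many bits of the labels. For fixed $v_A$, it is an internal cochain on
\[
 S=(K^{\bullet+1}/L_A)\times\prod_e\Ch(\mathbb F_2^m,e)
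\]
for some standard $m$. Choose $b_c$ so that $c-\partial b_c$ has the smallest possible support. Choose $c^*$ with the smallest possible support subject to $\partial c^*=\partial c$. We make these choices internally, for one $v_A$ in each $K$-orbit, and extend them by invariance.

(i) For $E\in\cA_{A,J}$, the probability of $E$ given $v$ is $\EE(1_E\mid\cF_{A,\emptyset})$. By \eqref{eq:closed}, this is a function of $y$.

(ii) Let $\cD$ be a family of indices $(A,J')$ with $\emptyset\ne J'\subseteq J$. Let $u$ be a bounded, $K$-invariant internal lift of $1_E-\EE(1_E\mid\cF_\cD)$. For each $v_A$, choose $1$-bounded $L_A$-invariant internal functions on the $K^{J'}$ whose product has the largest real correlation with $u(v_A,\cdot)$. This choice too can be made $K$-invariantly, and then the product is $\cF_\cD$-measurable. So the largest correlation is infinitesimal on average, and hence for almost every $v_A$.

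(iii) The simplicial group $S$ is homotopy equivalent to $BL_A$, so $H^n(S;\ZZ/q)=0$ for $n\ge1$. Let $c$ be a measurable $n$-cocycle. Choose cochains $c_j$ as above that differ from $c$ with probability at most $2^{-j}$. By Corollary \ref{cor:small}(i) applied to $\partial c_j$, the cochain $c_j$ is within $O(2^{-j})$ of a cocycle, which is a coboundary. Put $b_j=b_{c_j}$. Then $\partial b_j$ is within $O(2^{-j})$ of $c$.

By the same corollary, the support of $(b_{j+1}-b_j)^*$ has measure $O(2^{-j})$. So
\[
 b_1+\sum_{j\ge1}(b_{j+1}-b_j)^*
\]
converges almost surely to a primitive of $c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:converse}]
The last vertex of a box of $X$ is a continuous function of the others. So we can choose $\varepsilon$ and a finite partition of $X$ with the following property. For a configuration within $\varepsilon$ of a box, the parts that contain the vertices $\omega\neq\vec1$ determine the value of $F$ at the last vertex to within $\eta/2$.

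If the claim fails, we obtain an example in an ultraproduct with $\|f\|=0$. Pull everything back to $G\times V$ by the map $(x,v)\mapsto x+\sum_iv_i$. Let $\mathcal L$ be generated by the Loeb measurable sets that are independent of some $v_i$. Then $B\in\mathcal L$, and $\EE(f\mid\mathcal L)=0$ by the Gowers--Cauchy--Schwarz inequality.

For $v^*\in V$, let $B(v^*)\in\mathcal L$ be the set of $(x,v)$ for which the box spanned by $v^*$ and $v$ lies in $B$. On this set, $F\circ\phi$ is within $\eta/2$ of an $\mathcal L$-measurable function.

Choose countably many of the sets $B(v^*)$ whose union has maximal measure. The remainder $B'\subseteq B$ meets every $B(v^*)$ in a null set. By Fubini's theorem, the boxes contained in $B'$ then have measure zero. By the Cauchy--Schwarz inequality, $B'$ is null. So on $B$ the function $F\circ\phi$ is within $\eta/2$ of an $\mathcal L$-measurable function. This gives $|\EE_Bf\,\overline{F\circ\phi}|\le\eta/2$, a contradiction.
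\end{proof}

\end{document}
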